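\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmn}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\fg}{\mathfrak{g}}
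\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cGr}{\mathbf{Gr}}
\newcommand{\cHk}{\mathbf{Hk}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\LG}{{}^{L}G}

\begin{document}
\title{Langlands parameters of epipelagic representations\\ in arbitrary residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Langlands parameter for every epipelagic representation, in the sense of the Reeder--Yu construction, of a tamely ramified reductive group over a non-archimedean local field. There is no condition on the residue characteristic. The construction uses vanishing cycles of an Artin--Schreier sheaf on an affine Grassmannian, and a rectifier which is a central extension rather than a character. We show that the semisimplification of this parameter is the Fargues--Scholze parameter, on the whole Weil group.
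\end{abstract}

\section*{Introduction}
Let $K$ be a non-archimedean local field with residue field $k$ of characteristic $p$. Imai and Tsushima \cite{IT} realize the Langlands parameters of the simple supercuspidal representations of $\mathit{GL}_n(K)$ in the cohomology of Artin--Schreier sheaves, with an explicit twist which plays the role of a rectifier. They treat the case $p\mid n$, where the parameters are not induced from characters of tame extensions. Their proof rests on a characterization by determinants and epsilon factors \cite{BH}, which is special to $\mathit{GL}_n$.

The simple supercuspidal representations \cite{GR} are the first examples of the epipelagic representations which Reeder and Yu \cite{RY} attach to stable functionals on Moy--Prasad quotients. These exist in every residue characteristic (cf.~\cite{FR}). For a general group $G$, Fargues and Scholze \cite{FS} associate a semisimple parameter $\varphi_\pi$ to every irreducible smooth representation $\pi$ of $G(K)$. For $\mathit{GL}_n$ this is the usual correspondence. Hence it is natural to ask for $\varphi_\pi$ when $\pi$ is epipelagic.

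For large $p$, parameters were constructed in \cite{RY} and \cite{Kal}. If $p$ does not divide the order of the Weyl group, Cotner and Feng \cite{CF} compute $\varphi_\pi$ on the inertia subgroup, and on a subgroup of finite index for non-singular $\pi$. For classical groups, see also \cite{Tam}. Over function fields, Heinloth--Ng\^o--Yun \cite{HNY} and Yun \cite{Yun} attach generalized Kloosterman sheaves to those epipelagic representations of quasi-split groups whose depth zero datum extends to a character of the whole reductive quotient. Xu and Yi \cite{XY} determine the local monodromy of many of these sheaves when $p$ is prime to the order of the grading, and discuss a conjectural passage to mixed characteristic. Li-Huerta \cite{LH} compares Fargues--Scholze parameters over sufficiently close fields, modulo $\ell$ or on wild inertia.

In this paper, we determine $\varphi_\pi$ for all $K$ and $p$, for all tamely ramified $G$, quasi-split or not, and for all $\pi$ which contain a stable functional.

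We state the result. Let $x$ be a point of the building of $G$. Let $\lambda$ be a stable functional on the first Moy--Prasad quotient of $G(K)_{x,0+}$, and $\chi_\lambda$ the corresponding character of $G(K)_{x,0+}$. These data define an open subspace $\Gamma_t$ of an affine Grassmannian over $k((t))$ and a function $f$ on $\Gamma_t$. For a representation $V$ of $\LG$ with Satake sheaf $\cS_V$, we put
\[
 \Kl_V=H^0_{\mathrm c}\bigl(\Gamma_{t,\overline{k((t))}},\ \cS_V\otimes\cL_\psi(-f)\bigr).
\]
We show that $\Kl_V=\bigoplus_{y\in X}\Kl_{V,y}$, where $X$ is a commutative group of critical points of $f$. Evaluation at infinity gives a homomorphism $a$ from $X$ to a commutative group scheme $A$ over $k$, and $A(k)$ acts on the $\chi_\lambda$-isotypic part of any representation of $G(K)$. For a character $\rho$ of $A(k)$, let $\cK_\rho$ be its character sheaf. We construct a parameter $\tau_{\lambda,\rho}$ such that
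\[
 V\circ\tau_{\lambda,\rho}=\bigoplus_{y\in X}\Kl_{V,y}\otimes\cK_{\rho,a(y)}\otimes\cN_{a(y)},
\]
where $\cN$ is a central extension of $\pi_0(A)$. It is trivial on the ramification subgroup of upper index $1$, so we can regard it as a parameter of $W_K$. The construction does not use any form of the local Langlands correspondence.

\begin{thmn}
Let $\pi$ be an irreducible smooth representation of $G(K)$ whose $\chi_\lambda$-isotypic part contains $\rho$. Then $\varphi_\pi$ is $\hG$-conjugate to the semisimplification of $\tau_{\lambda,\rho}$.
\end{thmn}

The case where $G=\mathit{GL}_n$ and $x$ is the barycenter of an alcove concerns the representations of \cite{IT}. We do not treat wildly ramified groups, non-stable functionals or larger depth.

In Section \ref{sec:epi}, we describe tame groups by $\mu_N$-equivariant loops. In Section \ref{sec:gal}, we construct $\tau_{\lambda,\rho}$. The space $\Gamma_t$ and the vanishing on non-trivial bundles are due to \cite{HNY} and \cite{Yun}. We prove the facts that we need, because the functor $V\mapsto\Kl_V$, with the monoidal structure given by convolution, is not always symmetric. The rectifier $\cN$ corrects this.

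In Section \ref{sec:llc}, we state the main theorem and reduce it to two equalities of traces. In Section \ref{sec:def}, we realize $\Kl_V$ on the $B_{\mathrm{dR}}^+$-Grassmannian. We use a family of period rings joining $K$ and $k((t))$, an idea taken from Bando \cite{Ba1}. In Section \ref{sec:mod}, we map this realization to the Hecke stack of the Fargues--Fontaine curve. Here the partial Frobenius becomes a cyclic rotation of the legs, as for the shtukas in \cite{Laf}. In Section \ref{sec:tr}, we prove the equalities of traces. Section \ref{sec:ex} contains two examples.

\subsection*{Notation}
We fix a uniformizer $\varpi$ of $K$, a prime $\ell\neq p$, a square root of $q=|k|$ in $\Ql$, and a non-trivial character $\psi\colon k\to\Ql^\times$.
\begin{itemize}
\item $W_K$ is the Weil group and $W_K^1$ its ramification subgroup of upper index $1$. A lift of the geometric Frobenius element has degree $1$.
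\item $\mathbf C$ is the completion of an algebraic closure of $K$, and $C$ is its tilt.
\item $W(R)$ is the ring of Witt vectors of $R$.
\item $\cL_\psi(f)$ is the Artin--Schreier sheaf with trace function $\psi\circ f$.
\item $\LG=\hG\rtimes Q$, where $Q$ is a sufficiently large finite tame quotient of $W_K$.
\end{itemize}
Statements on $\ell$-adic cohomology are proved with coefficients $\Lambda=\cO/\ell^j$, where $\cO$ is the ring of integers of a large finite extension of $\mathbb Q_\ell$. We then take the limit over $j$ and tensor with $\Ql$.

\section{Epipelagic representations}\label{sec:epi}
\subsection{Tame groups}
Let $\bH$ be a connected reductive group over $W(k)$ with an action of the group scheme $\mu_N$. We allow $p\mid N$. For a $W(k)$-algebra $D$ and $z\in D$, let $\cP_z(D)$ be the group of $\mu_N$-equivariant morphisms
\[
 g\colon\Spec D[\zeta]/(\zeta^N-z)\longrightarrow\bH .
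\]
Since $\mu_N$ is linearly reductive, $\cP$ is a smooth affine group scheme over the $z$-line. It is a form of $\bH$ where $z\neq0$. For $c\in D^\times$, the substitution $g\mapsto g(\zeta/c)$ identifies $\cP_{z/c^N}$ with $\cP_z$.

\begin{lem}
Let $G$ be a connected reductive group over $K$ which splits over a tame extension. Let $x$ be a rational point of its reduced building. Then we can choose $\bH$ and $N$ so that $G=\cP_\varpi$ over $K$ and
\[
 G(K)_{x,i/N}=\{g\in\cP_\varpi(\cO_K)\mid g\equiv1\bmod\zeta^i\}\quad\text{for }i\geq1 .
\]
\end{lem}
\begin{proof}
By \cite[\S3]{PZ}, the group $G$ is the fiber at $z=\varpi$ of a reductive group over $W(k)[z^{\pm1}]$ of the following form. Over $W(\bar k)$, it is the twist of a pinned split group by the cover $z^{1/e}$, where $p\nmid e$. Its Frobenius is the quasi-split one composed with conjugation by an element of the normalizer of the adjoint maximal torus.

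We may assume that $x$ lies in the corresponding apartment, and view it as a rational cocharacter. Take a multiple $N$ of $e$ such that $Nx$ is integral, and conjugate by $\zeta^{Nx}$. Then the twist is given by an action of $\mu_N$. The Frobenius becomes independent of $\zeta$, because it fixes $x$. It defines the $W(k)$-form $\bH$. The filtration is checked on the torus and on the root subgroups.
\end{proof}

\subsection{Stable functionals}
Let $\fh=\Lie\bH_k$. Let $\fh_i$ be the space of $v\in\fh$ such that $\zeta^iv$ is $\mu_N$-invariant. Let $\bL$ be the identity component of $\bH_k^{\mu_N}$. Let $Z$ be the largest central torus of $\bH$ on which $\mu_N$ acts trivially. Let $d$ be the least positive integer such that $\fh_d\neq0$.

We fix a linear form $\lambda\colon\fh_d\to k$ which is \emph{stable}: its $\bL$-orbit is closed and its stabilizer is finite modulo $Z$. We assume $d<N$, which follows from stability unless $G$ is a torus. We extend $\lambda$ by zero on the other weight spaces of $\fh$. The Hilbert--Mumford criterion gives the following, over any algebraically closed extension of $k$:
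\begin{itemize}
\item[(S)] If a cocharacter of $\bL$ does not factor through $Z$, then $\lambda$ is non-zero on the sum of its positive weight spaces in $\fh_d$.
\end{itemize}

An equivariant $g$ with $g\equiv1\bmod\zeta$ satisfies $g\equiv1+g_d\zeta^d\bmod\zeta^{d+1}$. We put $\lambda(g)=\lambda(g_d)$, which is additive in $g$. In particular, $\chi_\lambda=\psi\circ\lambda$ is a character of $P^+=G(K)_{x,0+}$.

We call an irreducible smooth $\Ql$-representation $\pi$ of $G(K)$ \emph{epipelagic} if the isotypic part $\pi^{\chi_\lambda}$ is non-zero for some $x$ and some stable $\lambda$. Such $\pi$ is supercuspidal by \cite[Proposition 2.4]{RY}. A point which carries a stable functional is a barycenter \cite[\S3]{RY}, so the rationality of $x$ is no restriction.

\section{Galois representations}\label{sec:gal}
\subsection{Bundles on the projective line}
For $v\in D^\times$, let $\Gr_v$ be the affine Grassmannian of $\cP$ at $z=v$, and $L^+$ the positive loop group. A point of $\Gr_v$ is a $\mu_N$-equivariant $\bH$-bundle on the projective $\zeta$-line, trivialized outside $\zeta^N=v$.

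Let $\Gamma_v(D)$ be the group of equivariant $g\in\bH(D[\zeta,(\zeta^N-v)^{-1}])$ such that $g(0)=1$ and, \'etale locally on $\Spec D$,
\[
 g=\nu(\zeta)g^-,\qquad \nu\in X_*(Z),\quad g^-\text{ regular at }\zeta=\infty .
\]
We put
\[
 a(g)=\nu(\zeta)g^-(\infty).
\]
This is a homomorphism to the smooth group $\widetilde\bL$ of equivariant maps of the form $\nu(\zeta)h$ with $h$ constant.

The ind-scheme $\Gamma_v$ is ind-affine. It maps isomorphically onto the open locus of $\Gr_v$ where the associated $\bH_{\mathrm{ad}}$-bundle is trivial. Indeed, on this locus the trivialization at $\zeta=0$ extends uniquely to a trivialization on the affine line which is regular at $\infty$ modulo the center, and the extension is equivariant by uniqueness. We write $\Gr=\Gr_1$ and $\Gamma=\Gamma_1$. If $\epsilon=z-1$ and $\fg((\epsilon))$ is the Lie algebra of the loop group, we have
\begin{equation}\label{eq:lie}
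 \fg((\epsilon))=\Lie\Gamma\oplus\fg[[\epsilon]].
\end{equation}

In the rest of this section, we work over $k$. Let $f$ be the function $g\mapsto\lambda(g)$ on $\Gamma_v$, and put $\cL=\cL_\psi(-f)$. Let $\Bun$ be the smooth stack of equivariant $\bH$-bundles with an equivariant trivialization at $0$, whose fiber at $\infty$ is locally equivariantly trivial. The formal trivializations at $0$, pushed out by $\lambda$, form a $\mathbb G_{\mathrm a}$-torsor over $\Bun$. A \emph{twisted sheaf} is a complex on this torsor which is equivariant against $\cL_\psi^{-1}$. The torsor has a tautological section over $\Gr_v$, and a canonical section where the $\bH_{\mathrm{ad}}$-bundle is trivial. Their difference is $f$. Hence the extension by zero of $\cL$ is the pullback of a twisted sheaf.

\begin{lem}\label{lem:aut}
Let $\cE$ be a geometric point of $\Bun$ whose $\bH_{\mathrm{ad}}$-bundle is non-trivial. Then $\lambda$ is non-zero on $\Lie\Aut(\cE)$, and every twisted sheaf vanishes over $\cE$.
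\end{lem}
\begin{proof}
The Harder--Narasimhan reduction of $\cE$ is to a proper parabolic subgroup. It is $\mu_N$-stable, since it is unique and has no infinitesimal deformation. Its nilradical $\mathfrak n$ is a sum of equivariant line bundles of positive degree. At $0$, the parabolic subgroup has a $\mu_N$-stable Levi subgroup by linear reductivity. So the fiber of $\mathfrak n$ at $0$ is the positive part of a cocharacter of $\bL$.

By (S), some summand $\cO(j)$ of $\mathfrak n$ has a generator $e$ on the affine line with $e(0)\in\fh_d$ and $\lambda(e(0))\neq0$. We take $j$ maximal. The section $\zeta^de=\zeta^{d-j}(\zeta^je)$ is invariant, and $\zeta^je$ is a generator at $\infty$. Hence $\fh_{d-j}\neq0$, and $d\leq j$ by the minimality of $d$. So $\zeta^de$ is a global section. This proves the first claim.

The automorphisms lying in the unipotent subgroup of Harder--Narasimhan degree $\geq j$ form a smooth connected group. On this group, $\lambda$ factors through a non-zero linear form on the vector quotient of degree $j$. So $\lambda^*\cL_\psi$ is non-trivial on it, which gives the second claim.
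\end{proof}

Let $\Gr^\lambda\subset\Gr$ be the closed locus where the constant section $\lambda$ of the coadjoint bundle has no pole along $\zeta^N=1$.

\begin{lem}\label{lem:X}
{\rm 1.} The set $\Gr^\lambda(\bar k)$ is the subgroup of $\Gamma(\bar k)$ fixing $\lambda$. It meets each Schubert variety in a finite set.\\
{\rm 2.} For $y,y'\in\Gr^\lambda(\bar k)$ and independent variables $\zeta,\zeta'$, the elements $y(\zeta)$ and $y'(\zeta')$ commute.\\
{\rm 3.} A point $g$ of $\Gamma$ lies in $\Gr^\lambda$ if and only if $df$ vanishes at $g$ on the $L^+$-orbit of $g$.
\end{lem}
\begin{proof}
At a point of $\Gr^\lambda\setminus\Gamma$, the pairing of $\lambda$ with the section $\zeta^de$ above would be a non-constant regular function on the projective line. So $\Gr^\lambda\subset\Gamma$. On $\Gamma$ the coadjoint bundle is trivial, and $\lambda$ has no pole exactly when $g^{-1}\lambda$ is constant. The intersection with a Schubert variety is proper and affine. This proves the claim 1.

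For $c^N\neq1$, the loop $y'_c=y'(c\zeta)$ lies in $L^+$ and preserves $\Gr^\lambda$. It equals $1$ at $c=0$. So it fixes every point of $\Gr^\lambda$. Hence the commutator of $y$ and $y'_c$ is regular at $z=1$. By symmetry, it is regular at $z=c^{-N}$. It is regular at $\infty$ and equals $1$ at $0$, so it is trivial. This proves the claim 2.

For $\eta\in\fg((\epsilon))$, we put $\omega(\eta)=\mathrm{Res}_{z=1}\langle\lambda,\eta\rangle\zeta^{-d}\,dz/z$. Then $\omega$ vanishes on $\fg[[\epsilon]]$, and equals $-df$ on $\Lie\Gamma$ by the residue theorem. We identify the tangent space at $g$ with $\Lie\Gamma$ by right translation. The tangent space of the orbit is then the projection of $g\,\fg[[\epsilon]]g^{-1}$ under \eqref{eq:lie}. So $df$ vanishes on it if and only if $\omega$ vanishes on $g\,\fg[[\epsilon]]g^{-1}$. This means that $g\in\Gr^\lambda$.
\end{proof}

\subsection{Vanishing cycles}
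By a \emph{gallery variety}, we mean the variety $Y$ of galleries of facets of a fixed type which start at the base vertex and end at a point of $\Gr$. It is an iterated bundle of partial flag varieties, with an $L^+$-equivariant proper map $m_Y\colon Y\to\Gr$. For a dominant cocharacter $\mu$, the facets met by the segment $[0,\mu]$ give the generalized Bott--Samelson resolution of $\Gr_{\leq\mu}$, which is an isomorphism over the open orbit. By induction on the support, the complexes $Rm_{Y*}M$ for finite $\Lambda$-modules $M$ generate the category of bounded constructible $L^+$-equivariant complexes.

Let $V\mapsto\cS_V$ be the Satake functor, normalized to weight zero by $\sqrt q$. Geometrically it is a functor on $\Rep\hG$, and an action of $\LG$ on $V$ gives a Weil structure on $\cS_V$. For a point $y$ of $\Gr$, let $|y|\in\mathbb Z/2$ be the parity of the dimension of its orbit. If this is constant on the support of $\cS_V$, we write it as $|V|$.

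We put $K'=k((t))$ and choose an $N$-th root $t_N$ of $t$. The substitution $g\mapsto g(\zeta/t_N)$ identifies $\Gamma_{\overline{K'}}$ with $\Gamma_{t,\overline{K'}}$. The sheaf $\cL$ on $\Gamma_t$ becomes $\cL_\psi(-t_N^{-d}f)$. We take nearby cycles on the constant model $\Gr$ over $\bar k[[t_N]]$. Let $j\colon\Gamma_t\to\Gr_t$ be the inclusion.

\begin{prop}\label{prop:loc}
Let $\cS$ be a bounded constructible $L^+$-equivariant complex. The nearby cycles of $j_!(\cS\otimes\cL)$ and of $Rj_*(\cS\otimes\cL)$ are supported on $\Gr^\lambda$. In particular,
\[
 R\Gamma_{\mathrm c}(\Gamma_{t,\overline{K'}},\cS\otimes\cL)\simeq R\Gamma(\Gamma_{t,\overline{K'}},\cS\otimes\cL)\simeq\bigoplus_{y\in\Gr^\lambda}R\Psi(\cS\otimes\cL)_y .
\]
\end{prop}
\begin{proof}
By d\'evissage and proper base change, we may work on a gallery variety $Y$ with constant $\cS$. Let $\cK$ be either extension of $\cL$ to $Y$. Nearby cycles commute with smooth pullback and with external products \cite[Th\'eor\`eme 4.7]{Ill}. They vanish for $\cL_\psi(-t_N^{-d}T)$ on the $T$-line \cite[(1.3.1.2)]{Lau}. With Lemma \ref{lem:X}.3, this settles the points over $\Gamma\setminus\Gr^\lambda$.

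The map $Y\to\Bun$ is smooth, because $\fg[[\epsilon]]$ surjects onto the tangent space of $\Bun$ by \eqref{eq:lie}. Let $p_1,p_2$ be the two smooth projections of $Y\times_{\Bun}Y$. The two tautological sections differ by a function $h$ on this scheme, and
\[
 p_1^*\cK\simeq p_2^*\cK\otimes\cL_\psi(-t_N^{-d}h).
\]
Let $y\in Y$ lie outside $m_Y^{-1}(\Gamma)$. The fiber of $p_2$ at $y$ contains the automorphism group of the bundle of $y$, on which $h=\lambda$. So $(p_2,h)$ is smooth at the identity automorphism by Lemma \ref{lem:aut}. Hence the nearby cycles of the right hand side vanish there. Those of the left hand side are $(R\Psi\cK)_y$.
\end{proof}

For $\cS=\cS_V$, the nearby cycles are perverse with finite support. So the cohomology is concentrated in degree $0$. We write it as
\[
 \Kl_V=\bigoplus_y\Kl_{V,y}.
\]
The group $W_{K'}$ permutes the summands through its action on $\Gr^\lambda(\bar k)\subset\Gamma_t(\overline{K'})$. Let $X$ be the set of $y$ such that $\Kl_{V,y}\neq0$ for some $V$.

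\subsection{Convolution}
The compactly supported cohomology of $\cS_V\otimes\cL$ on $\Gamma_v$ defines a complex $\mathcal Kl_V$ on the punctured $v$-line. It is a local system on a dense open subset $U$, with fiber $\Kl_V$ at $v=t$. We pass to a tame Kummer cover of the $v$-line when $V$ is only a representation of $\hG$.

Let $\Gamma_{v_1,v_2}$ be the analogous open subspace of the Beilinson--Drinfeld Grassmannian with two legs. Its inverse image in the convolution Grassmannian contains $\Gamma_{v_1}\times\Gamma_{v_2}$ as the locus where the intermediate $\bH_{\mathrm{ad}}$-bundle is trivial. Extension by zero gives a map
\begin{equation}\label{eq:conv}
 \mathcal Kl_V\boxtimes\mathcal Kl_{V'}\longrightarrow R\Gamma_{\mathrm c}\bigl(\Gamma_{v_1,v_2},(\cS_V*\cS_{V'})\otimes\cL\bigr)
\end{equation}
of complexes in $(v_1,v_2)$. It is an isomorphism. Indeed, integration over the second modification produces a twisted sheaf of the intermediate bundle, and we apply Lemma \ref{lem:aut}.

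At $v_1=v_2=t$, the map \eqref{eq:conv} makes $V\mapsto\Kl_V$ a monoidal functor. By Proposition \ref{prop:loc}, its inverse is the pullback in ordinary cohomology along the multiplication of $\Gamma_t$. So it sends $\Kl_{V,y}\otimes\Kl_{V',y'}$ into $\Kl_{V\otimes V',yy'}$. A monoidal functor preserves duals. Hence $X$ is a subgroup of $\Gr^\lambda(\bar k)$. It is commutative by Lemma \ref{lem:X}.2.

We put $A=Z\cdot a(X)\subset\widetilde\bL$. This is a smooth commutative group scheme over $k$ which fixes $\lambda$. By stability, $\pi_0(A)=A/Z$ is finitely generated. Conjugation by $A$ preserves $\Gamma_v$, $f$ and $\cS_V$. It fixes $X$ pointwise by Lemma \ref{lem:X}.2. So $\pi_0(A)$ acts on $\mathcal Kl_V$ and on each $\Kl_{V,y}$.

\begin{prop}\label{prop:braid}
There is a Galois-invariant alternating bicharacter $B$ of $X$ such that $a(y)$ acts on every $\Kl_{V',y'}$ by the scalar $(-1)^{|y||y'|}B(y,y')$. The commutativity constraint of $\Rep\hG$ induces
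\[
 \Kl_{V,y}\otimes\Kl_{V',y'}\to\Kl_{V',y'}\otimes\Kl_{V,y};\quad e\otimes e'\mapsto B(y,y')\,e'\otimes e .
\]
Both $B$ and the parity factor through $\pi_0(A)$.
\end{prop}
\begin{proof}
The isomorphisms \eqref{eq:conv} for the two orders of the legs give an automorphism $R$ of $\mathcal Kl_V\boxtimes\mathcal Kl_{V'}$ on $U\times U$. On the diagonal, $R$ followed by the flip is the constraint defined by fusion. This is $(-1)^{|V||V'|}$ times the constraint of $\Rep\hG$.

We compute $R$ at $(t,v)$ for $v\in U(\bar k)$. For $g_1\in\Gamma$, $g_2\in\Gamma_v$ and a variable $c$, we define $g_1'\in\Gamma$ and $g_2'\in\Gamma_v$ by
\begin{equation}\label{eq:R}
 g_1(\zeta/c)\,g_2(\zeta)=g_2'(\zeta)\,g_1'(\zeta/c).
\end{equation}
At $z=v$, the positive loop $\nu(c)g_1(\zeta/c)$ is regular at $c=0$, with value $a(g_1)$. So $g_2'$ is regular near $c=0$, with value $a(g_1)g_2a(g_1)^{-1}$. The class of $g_1'$ in $\Gr$ is that of $g_2'(c\zeta)^{-1}g_1$. So $g_1'$ is regular near $c=0$, with value $g_1$. The same argument applies to the inverse map.

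Put $c=t_N$. Then \eqref{eq:R} is an isomorphism between two neighborhoods of the special fiber of $\Gamma\times\Gamma_v$ over $\bar k[[t_N]]$, and it preserves $t_N^{-d}f(g_1)+f(g_2)$. It induces $R$ on the compactly supported cohomology of the nearby cycles, which are $\bigoplus_y\Kl_{V,y}\boxtimes(\cS_{V'}\otimes\cL)$. On $\{y\}\times\Gamma_v$ the induced map is $T\otimes a(y)$. Here $T\colon\Gamma_v\to\mathit{GL}(\Kl_{V,y})$ is the locally constant function obtained in the same way with $\cS_{V'}$ omitted.

Next, put $c=c't_N$ with $c'$ in the affine line. Then \eqref{eq:R} preserves $t_N^{-d}f(g_1)+c'^df(g_2)$. So $T$ extends to a locally constant function of $(g_2,c')$. At $c'=0$ we have $g_1'=g_1$. Hence $T=1$.

We conclude that $R=\sum_y\mathrm{pr}_y\otimes a(y)$ at $(t,v)$. Both sides are endomorphisms of a local system on $\{t\}\times U$, so the equality holds at $(t,t)$ as well.

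The constraint is an involution. So $a(y')\otimes a(y)=1$ on $\Kl_{V,y}\otimes\Kl_{V',y'}$. Hence $a(y)$ acts on $\Kl_{V',y'}$ by a scalar independent of $V'$. This defines $B$, and $B(y,y')B(y',y)=1$. If $B(y,y)=-1$, a non-zero $e\in\Kl_{V,y}$ gives a non-zero element $e^{\otimes n}$ of $\Kl_{\wedge^nV}$ for all $n$, which is absurd. So $B$ is alternating, and $a(y)$ acts on $\Kl_{V,y}$ by $(-1)^{|y|}$. The last claim follows, since $Z$ acts trivially.
\end{proof}

\subsection{Construction}
Let $\rho$ be a character of $A(k)$. By \cite[Theorem 2.5]{CR}, there is a commutative multiplicative rank one Weil sheaf $\cK_\rho$ on $A$ with trace function $\rho$, unique up to isomorphism.

We define the rectifier. Central extensions of an abelian group by $\Ql^\times$ are classified by their commutators. So there are lines $\cN_a$ for $a\in\pi_0(A)(\bar k)$, with an associative multiplication such that
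\[
 n'n=B(a,a')\,nn'\qquad(n\in\cN_a,\ n'\in\cN_{a'}),
\]
and the geometric Frobenius lifts to an automorphism of $\cN$. The lift acts on the lines over the fixed points by a character. Every character of a subgroup of $\pi_0(A)(\bar k)$ extends to the whole group. So we can and do choose the lift to act by $(-1)^{|a|}$ on $\cN_a$ for every fixed $a$. We let inertia act trivially on $\cN$.

From now on, $a(y)\in A(\overline{K'})$ is computed in $\Gamma_t$. By Proposition \ref{prop:braid},
\begin{equation}\label{eq:tau}
 V\longmapsto\bigoplus_{y\in X}\Kl_{V,y}\otimes\cK_{\rho,a(y)}\otimes\cN_{a(y)}
\end{equation}
is a symmetric monoidal functor on $\Rep\hG$. Hence it is isomorphic to the forgetful functor. The group $W_{K'}$ acts by tensor automorphisms on its restriction to $\Rep\LG$, and tautologically on $\Rep Q$. We obtain a parameter
\[
 \tau'_{\lambda,\rho}\colon W_{K'}\longrightarrow\LG(\Ql)
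\]
up to $\hG$-conjugacy.

We transfer it to $K$. Let $t\in C$ satisfy $t^\sharp\in\varpi(1+\varpi\cO_{\mathbf C})$. If $K$ has characteristic $p$, we always take $t=\varpi$. The stabilizer $W_t\subset W_K$ of $t$ maps to $W_{K'}$. The second claim below is a form of the theorem of Deligne \cite{Del} (cf.~\cite{Hat}).

\begin{lem}\label{lem:ram}
{\rm 1.} The group $W_{K'}^1$ acts trivially on every $\Kl_V$, and $\tau'_{\lambda,\rho}$ is trivial on $W_{K'}^1$.\\
{\rm 2.} The group $W_t\cap W_K^1$ maps into $W_{K'}^1$. If $t^\sharp=\varpi$, then $W_tW_K^1=W_K$.
\end{lem}
\begin{proof}
We use the following description of the upper numbering (\cite[Appendice]{Del}, \cite{AS}). Let $h$ be $T^m$ times a unit in $\cO_{\breve K}[[T]]$, and assume that $h-\varpi$ has simple roots. Then
\[
 D_h=\{T\mid|h(T)/\varpi-1|\leq|\varpi|\}
\]
is a disjoint union of discs, and $\pi_0(D_h)$ is the set of $W_K^1$-orbits of roots of $h-\varpi$. The same holds for $(K',t)$.

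For the claim 1, it therefore suffices to show that $\mathcal Kl_V$ is constant on the disc $v=tu$, $|u-1|\leq|t|$. The other factors in \eqref{eq:tau} are tame. We identify $\Gamma_{tu}$ with $\Gamma_u$ as before. The family $\Gr_u$ over $\bar k[[u-1]]$ is constant. So the locus of points reducing into $\Gamma$ does not depend on $u$. On this locus, $f$ changes with $u$ by a multiple of $t$. Since $d<N$, the function $t_N^{-d}f$ changes by a topologically nilpotent function, and $\cL$ does not change. Restriction to this locus maps the local system $\mathcal Kl_V$ to a constant sheaf. This map is an isomorphism at $u=1$ by Proposition \ref{prop:loc}, and hence everywhere.

For the claim 2, we may assume that $K$ has characteristic $0$. Let $h'\in\bar k[[T]]$ define a finite separable extension of $\bar k((t))$ by $h'(T)=t$, and let $h$ be its Teichm\"uller lift. The map $\sharp$ induces an equivariant isometry
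\[
 C^\times/(1+t\cO_C)\simeq\mathbf C^\times/(1+\varpi\cO_{\mathbf C}).
\]
The sets $D_{h'}$ and $D_h$ are unions of cosets, and they correspond to each other. So $\pi_0(D_{h'})\simeq\pi_0(D_h)$ as $W_t$-sets, which gives the first assertion. For $h=T^{p^n}$, the set $D_h$ is a single disc. So $W_K^1$ acts transitively on the $p^n$-th roots of $\varpi$, which gives the second.
\end{proof}

We fix $\varpi^\flat\in C$ with $(\varpi^\flat)^\sharp=\varpi$. By Lemma \ref{lem:ram}, there is a unique parameter
\[
 \tau_{\lambda,\rho}\colon W_K\longrightarrow\LG(\Ql)
\]
which is trivial on $W_K^1$ and agrees with $\tau'_{\lambda,\rho}$ on $W_{\varpi^\flat}$.

\section{Local Langlands correspondence}\label{sec:llc}
We recall what we need from \cite{FS}. We work over $\bar k$. We have $\mathrm{Div}^1=[\Spd C/W_K]$. Here $\gamma\in W_K$ of degree $m$ acts by the composite $\gamma^\dagger$ of the Galois action and the $m$-th power of the absolute $q$-Frobenius. Let $V=\boxtimes_{i\in I}V_i$ be a representation of $(\LG)^I$.
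\begin{itemize}
\item[(F1)] The sheaf $\cS_V$ on the local Hecke stack over $(\mathrm{Div}^1)^I$ is the direct image of the twisted product of the $\cS_{V_i}$ from the convolution stack, for any order of $I$. On such sheaves, restriction to the locus of distinct legs is fully faithful. On the diagonal, the resulting commutativity constraint differs from that of $\Rep\hG$ by the parity sign \cite[VI.9]{FS}.
\item[(F2)] For a sheaf $\cF$ on $\Bun_G$, the Hecke transform $T_V\cF$ with kernel $\cS_V$ is pulled back from $\Bun_G\times[*/W_K^I]$ \cite[IX.2]{FS}.
\item[(F3)] Let $\pi$ be irreducible, and let $\cF$ be its extension by zero from the open stratum $[*/G(K)]$. Let $\alpha\colon\mathbf1\to V$ and $\beta\colon V\to\mathbf1$ be invariant under the diagonal $\hG$. For $(\gamma_i)\in W_K^I$, the operator $T_\beta\circ(\gamma_i)\circ T_\alpha$ acts on $\cF$ by the scalar $\beta\circ(\varphi_\pi(\gamma_i))\circ\alpha$ \cite[IX.4]{FS}.
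\end{itemize}
Our convention is that the fiber of $T_V\cF$ at the trivial bundle is the cohomology of $\cS_V\otimes\cF$ on the Grassmannian, where $gL^+$ is sent to the modification with lattice $gL^+$. For $\mathit{GL}_1$, this gives the class field theory which sends uniformizers to geometric Frobenius elements. The opposite convention composes $\varphi_\pi$ with the Chevalley involution.

Let $J\subset G(K)$ be the group of elements $\nu(\zeta)h$, where $h\in\bH(\cO_K[\zeta])$ is congruent modulo $\varpi$ to a constant $\bar h\in\bH(k)$ with $\nu(\zeta)\bar h\in A(k)$. It is an extension of $A(k)$ by $G(K)_{x,1}$, and it normalizes $\chi_\lambda$. Since $d<N$, the group $A(k)$ acts on $\pi^{\chi_\lambda}$. A subgroup of finite index acts through the center of $G(K)$. So $\pi^{\chi_\lambda}$ is a sum of characters of $A(k)$, and the following theorem applies to every epipelagic representation.

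\begin{thm}\label{thm:main}
Let $\pi$ be an irreducible smooth representation of $G(K)$. Let $\rho$ be a character of $A(k)$ which occurs in $\pi^{\chi_\lambda}$. Then $\varphi_\pi$ is $\hG$-conjugate to the semisimplification of $\tau_{\lambda,\rho}$.
\end{thm}

\begin{cor}
Assume that $G$ is semisimple. Then $V\circ\varphi_\pi$ and $\Kl_V$ have the same character on the inertia subgroup of $W_{\varpi^\flat}$. If $V$ has a parity and $\gamma\in W_{\varpi^\flat}$ has degree $1$, then
\[
 \tr(\varphi_\pi(\gamma);V)=(-1)^{|V|}\sum_{y\in X,\ \gamma y=y}\rho(a(y))\,\tr(\gamma;\Kl_{V,y}).
\]
\end{cor}
\begin{proof}
The group $A$ is \'etale in this case. So the claims follow from Theorem \ref{thm:main} and \eqref{eq:tau}.
\end{proof}

\begin{prop}\label{prop:char}
Let $\varphi$ be a semisimple parameter. It is conjugate to the semisimplification of $\tau=\tau_{\lambda,\rho}$ if it satisfies the following conditions.
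\begin{itemize}
\item[{\rm(i)}] Let $V_1,\dots,V_n$ be representations of $\LG$, each having a parity. Let $\phi\in\End_{\hG}(\bigotimes V_i)$, and let $\gamma_1,\dots,\gamma_n\in W_{\varpi^\flat}$ have degree $1$. Then
\[
 \tr\Bigl(\phi\circ\bigotimes\varphi(\gamma_i)\Bigr)=\tr\Bigl(\phi\circ\bigotimes\tau(\gamma_i)\Bigr).
\]
\item[{\rm(ii)}] We have $\tr(\varphi(\gamma);V)=\dim V$ for all $V$ and all $\gamma\in W_K^1$.
\end{itemize}
\end{prop}
\begin{proof}
The functions $(g_i)\mapsto\tr(\phi\circ\bigotimes g_i)$ span the functions on $(\LG)^n$ which are invariant under conjugation by $\hG$. The elements of degree $1$ generate $W_{\varpi^\flat}$. So (i) says that $\varphi$ and $\tau$ have the same pseudocharacter on $W_{\varpi^\flat}$. The group $\varphi(W_K^1)$ is finite, so it is trivial by (ii). By Lemma \ref{lem:ram}.2, the pseudocharacters agree on $W_K$. A semisimple parameter is determined by its pseudocharacter \cite[Proposition 11.7]{Laf}.
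\end{proof}

We verify (i) and (ii) for $\varphi_\pi$ in Propositions \ref{prop:frob} and \ref{prop:depth}.

\section{Deformation of the period ring}\label{sec:def}
\subsection{A family of Grassmannians}
We write $\cO_K=W(k)[[z]]/(p-z\eta)$ with $z\mapsto\varpi$. We take $\eta=0$ if $K$ has characteristic $p$. We fix $t\in C$ and $u_1\in1+zW(\cO_C)[[z]]$ such that $z-[t]u_1$ generates the kernel of $W_{\cO_K}(\cO_C)\to\cO_{\mathbf C}$. Then $t^\sharp\in\varpi(1+\varpi\cO_{\mathbf C})$. The basic example is $(t,u_1)=(\varpi^\flat,1)$, and we use only this one in characteristic $p$. Let $W_0\subset W_t$ be the stabilizer of the pair. It acts on all the objects of this section.

Let $\bD$ be the closed perfectoid unit disc over $C$ with coordinate $s$. For an affinoid perfectoid space $\Spa(R,R^+)$ over $\bD$, we put
\begin{gather*}
 \bW=W(R^+)[[z]]/(p-[s]z\eta),\qquad u=1+[s](u_1-1),\\
 \xi=z-[t]u,\qquad w=z/[t],\qquad\epsilon=w-u .
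\end{gather*}
The ring $\bW$ is $z$-adically complete and $z$-torsion free, with $\bW/z=R^+$. So $(z,[t])$ is a regular sequence in either order. The ring $\bW/\xi$ is the quotient of $W(R^+)$ by a primitive element of degree one. Hence it is $R^{\sharp+}$ for an untilt $R^\sharp$, and $R^{\sharp+}/t^\sharp=R^+/t$.

Let $\bA$ and $\bB$ be the $\epsilon$-adic completions of $\bW[w]$ and $\bW[1/[t]]$. We have
\begin{equation}\label{eq:rings}
 \bA/\epsilon=R^{\sharp+},\quad\bB/\epsilon=R^\sharp,\quad\bA[1/\epsilon]\cap\bB=\bA,\quad\bA/[t]=(R^+/t)[[\epsilon]].
\end{equation}
After inverting $[t]$, we identify $\cP_w$ with $\cP_z$ by $g\mapsto g(\zeta/[t_N])$. The group $\cP_w$ is split reductive over $\bA$.

Let $\cGr$ be the v-sheaf $\cP_w(\bB[1/\epsilon])/\cP_w(\bB)$ over $\bD$, and $\cHk$ its quotient stack by $\cP_w(\bB)$. The fiber of $\cGr$ at $s=1$ is the $B^+_{\mathrm{dR}}$-Grassmannian of $G$ over $\mathbf C$. The fiber at $s=0$ is the analytification of $\Gr_t$ over $C$.

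A type of galleries defines an iterated flag bundle $\cY$ over $\bD$. The map $\cY\to\cGr$ is proper, since $\cP_w(\bB)$ is closed in $\cP_w(\bB[1/\epsilon])$. These maps cover $\cGr$ by the Cartan decomposition. Let $Y$ be the gallery variety of the same type for $\Gr_u$ over $W(\bar k)[[u-1]]$. The homomorphism $\bW[[\epsilon]]\to\bA$ gives a map
\begin{equation}\label{eq:arc}
 Y(\bW)\longrightarrow\cY(R,R^+).
\end{equation}
It is v-locally surjective, because flag varieties are smooth and proper and $\bW\to R^{\sharp+}$ is surjective. So every point of $\cGr$ is v-locally represented in $\cP_w(\bA[1/\epsilon])$. By \eqref{eq:rings}, we get a reduction map
\[
 \mathrm{red}\colon\cGr\longrightarrow\Gr(\cO^+/t),
\]
where the target is the v-sheaf associated to $(R,R^+)\mapsto\Gr(R^+/t)$.

In the sequel, $\delta$ denotes $t^{1/p^i}$ for a locally chosen large $i$. For $y\in X$, let $\cU_y\subset\cGr$ be the open locus where $\mathrm{red}\equiv y$ modulo some $\delta$. The function $t_N^{-d}f\circ\mathrm{red}$ on $\cU_y$ is well defined up to topologically nilpotent elements, since $d<N$. On such elements $T\mapsto T^q-T$ is bijective. So we have a sheaf $\cL=\cL_\psi(-t_N^{-d}f\circ\mathrm{red})$ on $\cU_y$.

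\subsection{Satake sheaves}
Let $\cD$ be the category of bounded complexes on $\cHk$ with bounded support, whose cohomology sheaves are finite and constant on each Schubert cell. Let $\cD_s$ be the analogous category on the fiber at $s=0$ or $s=1$.

\begin{lem}\label{lem:sat}
{\rm 1.} The category $\cD$ is generated by the direct images of constant sheaves on the spaces $\cY$. The restrictions $\cD\to\cD_s$ are equivalences, compatible with convolution.\\
{\rm 2.} With $\Ql$-coefficients, the resulting equivalence $\cD_1\simeq\cD_0$ identifies the two Satake functors, compatibly with the monoidal structures and the actions of $W_0$.
\end{lem}
\begin{proof}
Consider the partial affine flag spaces defined by $\bB$. A projection between two of them is proper and cohomologically smooth, with constant dualizing complex up to shift. It maps an Iwahori orbit onto an Iwahori orbit, with affine spaces as fibers. So pullback and direct image along it preserve the complexes which are constant on the Iwahori orbits. The direct image from $\cY$, and convolution with it, are composites of these operations. Hence these direct images lie in $\cD$. They generate $\cD$ by induction on the support, and convolution preserves constancy on the cells.

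We move the projections to the other side by adjunction. Then $R\Hom$ between two generators becomes $R\Hom$ between two complexes with constant cohomology sheaves on the classifying stack of $\cP_w(\bB)$. This stack has the cohomology of the classifying stack of the split reductive group, both over $\bD$ and on a fiber, since $\bD$ is acyclic (cf.~\cite[VI.4.1]{FS}). So the restriction is fully faithful. Its image contains generators of $\cD_s$. This proves the claim 1.

The equivalence commutes with restriction to the cells, so it preserves flat perverse sheaves and highest weights. It commutes also with $H^*(\cGr,-)$ and $H^*(\cHk,-)$. With $\Ql$-coefficients, the map $H^*(\cHk,\cS_V)\to H^*(\cGr,\cS_V)$ is surjective by parity vanishing. On either fiber, the tensor structure of $H^*(\cGr,-)$ defined by fusion is induced by the cup product on the convolution stack. Indeed, both are defined for two moving legs, and they agree where the legs are distinct (cf.~\cite{Zhu}, \cite{Ba2}). The cup product is defined in the family. So the equivalence respects the fiber functors with their tensor structures and gradings.

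We obtain an automorphism of $\hG$ which fixes all highest weights, fixes the regular cocharacter giving the grading, and commutes with $W_0$. It is therefore conjugation by an element of $\widehat T_{\mathrm{ad}}^{W_0}$, where $\widehat T$ is the standard maximal torus. This group is connected, since $W_0$ permutes the simple roots. So the element lifts to $\widehat T^{W_0}$, and the lift gives the required identification.
\end{proof}

Thus $V\mapsto\cS_V$ extends to a monoidal functor on the whole family.

We call a map $h$ of v-sheaves \emph{acyclic} if $\mathrm{id}\to Rh_*h^*$ is an isomorphism on bounded below complexes, after any base change. This property is v-local on the target and stable under composition. It holds for closed polydiscs. It holds also for countable products of closed discs, and for increasing unions of such products, by passage to the limit.

\begin{lem}\label{lem:const}
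For $\cS\in\cD$, the complex $R\Gamma(\cU_y,\cS\otimes\cL)$ maps isomorphically to the cohomology of the fibers at $s=0$ and $s=1$. The same holds for external products on $\cU_{y_1}\times_\bD\dots\times_\bD\cU_{y_n}$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:sat}.1, we may replace $\cGr$ by $\cY$ and take $\cS$ constant. For a flag variety, the fibers of the reduction from $R^{\sharp+}$ to $R^{\sharp+}/t^\sharp$ are locally closed polydiscs. By induction on the length of the gallery, $\cY\to\bD\times Y(\cO^+/t)$ is acyclic. So $\cY$ and its two fibers are acyclic over $Y(\cO^+/t)$. Both the open subspace and the sheaf $\cL$ are pulled back from $Y(\cO^+/t)$. The claim follows. The same argument works for products.
\end{proof}

\subsection{A group over the tubes}
Let $\cJ\subset\cP_z(\bW[1/z[t]])$ be the sheaf of groups of elements
\[
 b=[c]\,\nu(\zeta)h,\qquad c\in Z(R),\quad h\in\bH(\bW[\zeta]),
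\]
where $h$ is congruent modulo $z$ to a constant $\bar h\in\bH(R^+)$ with $\nu(\zeta)\bar h\in A(R^+)$. We put $\bar b=c\,\nu(\zeta)\bar h\in A(R)$. The homomorphism $b\mapsto\bar b$ is surjective. Its kernel is the congruence subgroup $\cJ_1\subset\cP_z(\bW)$ of level $z$.

For $y\in X$, let $\cG_y$ be the sheaf of pairs $(g,b)$ which satisfy the following conditions for some $\delta$.
\begin{itemize}
\item[(a)] We have $g\in\cP_z(\bW[1/[t]\xi])$ and $g\equiv1\bmod\zeta$.
\item[(b)] The image of $g$ in $\cP_w(\bB[1/\epsilon])$ lies in $\cP_w(\bA[1/\epsilon])$, and is congruent to $y$ modulo $[\delta]$.
\item[(c)] We have $b\in\cJ$ and $\bar b=a(y)$. The element $b^{-1}g$ lies in $\cP_z(\bW[1/z\xi])$, and is congruent to $1$ modulo $[\delta]$.
\end{itemize}
These conditions are multiplicative. So $\cG=\coprod_{y\in X}\cG_y$ is a group.

\begin{lem}\label{lem:G}
The map $\cG_y\to\cU_y$ which sends $(g,b)$ to the class of $g$ is acyclic. The pullback of $\cL$ is canonically $\cL_\psi(-\lambda(g))$.
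\end{lem}
\begin{proof}
By \eqref{eq:arc}, a point of $\cU_y$ lifts v-locally to $g_0\in\Gr_u(\bW)$ with $g_0\equiv y\bmod(z,[\delta])$. This ideal lies in the Jacobson radical, so $g_0\in\Gamma_u(\bW)$. We put $g=g_0(\zeta/[t_N])$. It satisfies (a) and (b), and
\begin{equation}\label{eq:lam}
 \lambda(g)=t_N^{-d}f(g_0\bmod z).
\end{equation}
Write $g_0=\nu(\zeta)g_0^-$. The entries of $g_0^-(\zeta/[t_N])$ are polynomials in $[t_N]/\zeta$ and $z/\xi$. So this element is congruent to $g_0^-(\infty)$ modulo $[t_N]$. Since $\widetilde\bL$ is smooth, there is $\nu(\zeta)h\in\widetilde\bL(\bW)$ with $h\equiv g_0^-(\infty)\bmod[\delta]$ and $h\equiv y^-(\infty)\bmod z$. Then $b=\nu(\zeta/[t_N])h$ satisfies (c). So the map is surjective.

Let $(g,b)$ and $(g',b')$ have the same image. We put $\kappa=g^{-1}g'$ and $b_1=b^{-1}b'\in\cJ_1$. The element $\kappa$ has no pole along $\xi$, so it lies in $\cP_z(\bW[1/[t]])$. It lies in $\cP_z(\bW[1/z\xi])$ by (c). Since $z\xi$ is not a zero divisor modulo $[t]$ or modulo $[\delta]$, we get
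\[
 \kappa\in\cP_z(\bW),\qquad\kappa\equiv1\bmod\zeta,\qquad\kappa\equiv b_1\bmod[\delta].
\]
Conversely, any such pair $(\kappa,b_1)$ lies in the fiber of $\cG$ over the base point, because $\zeta$ becomes divisible by $[t_N]$ in the coordinate $w$. So $\cG_y\to\cU_y$ is a torsor under the group of these pairs. For fixed $\delta$, the filtration by powers of $\zeta$ shows that this group is a countable product of closed discs. Hence the map is acyclic.

Finally, $\lambda(\kappa)\in\delta R^+$, because $\lambda(b_1)=0$. With \eqref{eq:lam}, this proves the last claim.
\end{proof}

From now on, $\cG$, $\cJ$ and $\cU_y$ denote the fibers at $s=1$.

\begin{prop}\label{prop:real}
There are isomorphisms $H^0(\cG_y,\cS_V\otimes\cL)\simeq\Kl_{V,y}$, natural in $V$ and compatible with $W_0$. The K\"unneth maps for the fiber products of these spaces over $C$ are isomorphisms. The pullback along the multiplication of $\cG$ is the inverse of the monoidal structure of $V\mapsto\Kl_V$.
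\end{prop}
\begin{proof}
All these maps are defined over $\bD$. By Lemmas \ref{lem:sat}, \ref{lem:const} and \ref{lem:G}, we may compute them at $s=0$. There $\cU_y$ is the tube of $y$ in the analytification of $\Gamma_t$. The cohomology of the tube of a closed point is the stalk of the nearby cycles \cite[Corollary 3.5]{Ber}. Further, $g\mapsto(g,a(y))$ is a multiplicative section of $\cG\to\coprod\cU_y$ at $s=0$. So the claims follow from the K\"unneth formula for nearby cycles and the description of the inverse of \eqref{eq:conv}.
\end{proof}

\section{Modifications of bundles}\label{sec:mod}
Let $\pi$ and $\rho$ be as in Theorem \ref{thm:main}. We first reduce to integral coefficients. Let $\chi\colon G\to\mathbb G_{\mathrm m}$ be a rational character. If $\chi$ has degree $j$ on the component of $y$, then $\chi(a(y))=(-z/t)^j$. So twisting $\pi$ by an unramified character composed with $\chi$ multiplies $\tau_{\lambda,\rho}$ by the dual central unramified character. The same holds for $\varphi_\pi$ by \cite[Theorem I.9.6]{FS}.

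Hence we may assume that the central character of $\pi$ has finite order. Then $\rho$ has finite order, and the supercuspidal representation $\pi$ has an admissible $\cO$-lattice. The sheaves below are formed from the reductions of this lattice modulo $\ell^j$. The excursion operators are compatible with this reduction.

We fix a non-zero $J$-equivariant map $\Xi\colon\pi\to\pi^{\chi_\lambda}\to\rho$. The local system $\cM=\cL_\psi(-\lambda(g))\otimes\cK_\rho(\bar b)$ on $\cG$ is multiplicative. By Proposition \ref{prop:real},
\[
 F(V)=H^0(\cG,\cS_V\otimes\cM)=\bigoplus_{y\in X}\Kl_{V,y}\otimes\cK_{\rho,a(y)}
\]
is a monoidal functor with an action of $W_0$. The absolute Frobenius acts trivially on cohomology. So $\gamma$ and $\gamma^\dagger$ act on $F(V)$ in the same way.

For a finite set $I$, let $\cG^I$ be the product over $\bar k$. It lies over $(\Spd C)^I$.

\begin{lem}\label{lem:kun}
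We have $H^0\bigl(\cG^I,\boxtimes_i(\cS_{V_i}\otimes\cM)\bigr)=\bigotimes_iF(V_i)$. This group maps isomorphically to the cohomology of the fiber over the diagonal.
\end{lem}
\begin{proof}
By Lemma \ref{lem:G}, we may replace each $\cG_y$ by $\cU_y$. We exhaust the support of $\cS_{V_i}$ in $\cU_y$ by quasi-compact open subspaces. For a product of these, the direct image to $(\Spd C)^I$ is constant by the K\"unneth formula. The space $(\Spd C)^I$ has trivial cohomology by \cite[Theorem 19.5]{Sch}. So restriction to the diagonal is an isomorphism, and this remains true in the limit. On the diagonal, we use Proposition \ref{prop:real}.
\end{proof}

Let $\cF$ be as in (F3). For $V=\boxtimes_{i\in I}V_i$, let $M(V)$ be the $\chi_\lambda$-isotypic part of the degree $0$ cohomology of the fiber of $T_V\cF$ at the trivial bundle. It carries an action of $W_K^I$. As a vector space it is $M(\bigotimes V_i)$. We have $M(\mathbf1)=\pi^{\chi_\lambda}$.

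\begin{prop}\label{prop:r}
For each total order $o$ of $I$, there is a map $r_o\colon M(V)\to\bigotimes_iF(V_i)$ with the following properties.\\
{\rm 1.} For one leg, $r\colon M(V)\to F(V)$ is natural for $\hG$-morphisms, and equals $\Xi$ for $V=\mathbf1$.\\
{\rm 2.} Identify $\cS_V$ on the diagonal with the convolution in the order $o$, by fusion. Then $r_o$ is the map $r$ for this convolution, followed by the monoidal isomorphism of $F$.\\
{\rm 3.} If all $\gamma_i\in W_0$ have degree $0$, then $r_o\circ(\gamma_i)=(\bigotimes\gamma_i)\circ r_o$.\\
{\rm 4.} Let $o=(I_1,I_2)$ consist of two consecutive blocks, and put $o'=(I_2,I_1)$. If $\gamma_i\in W_0$ has degree $1$ for $i\in I_1$ and degree $0$ for $i\in I_2$, then $r_o\circ(\gamma_i)=(\bigotimes\gamma_i)\circ r_{o'}$.
\end{prop}
\begin{proof}
Let $\mathrm{Mod}$ be the stack over $(\Spd C)^I$ which classifies a $P^+$-torsor and a modification, at the legs, of the associated $G$-bundle on the Fargues--Fontaine curve. By (F2),
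\[
 M(V)=H^0(\mathrm{Mod},\ \chi_\lambda^{-1}\otimes\cS_V\otimes\cF),
\]
and $(\gamma_i)$ acts by pullback along $(\gamma_i^\dagger)$. We construct a map $\cG^I\to\mathrm{Mod}$, and a morphism from the pullback of this sheaf to $\boxtimes(\cS_{V_i}\otimes\cM)$. By Lemma \ref{lem:kun}, these define $r_o$.

\emph{The map.} We number $I$ by $o$. Let $(g_i,b_i)_{1\leq i\leq n}$ be a point of $\cG^I$ over $\Spa(R,R^+)$. We put $g=g_1\cdots g_n$ and $b=b_1\cdots b_n$. Let $\sigma$ be the $q$-Frobenius of $\bW=W_{\cO_K}(R^+)$. The Fargues--Fontaine curve is the quotient by $\sigma$ of the locus $\varpi[\delta]\neq0$ in $\Spa\bW$, where $\delta$ is now any pseudo-uniformizer of $R$.

By (a) and Lang's theorem, the solutions of
\[
 g\,\sigma(e)=e,\qquad e\in\cP_\varpi(W_{\cO_K}(R)),\quad e\equiv1\bmod\zeta
\]
form a pro-\'etale $P^+$-torsor. Since $g$ converges near $\varpi=0$, so does $e$ \cite[Proposition 22.6.1]{SW}. The equation then continues $e$ meromorphically to the whole locus.

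By (c), we have $gb^{-1}\equiv1\bmod[\delta]$ for some $\delta$. On a fixed annulus, $\sigma^m(gb^{-1})-1$ is therefore $O(|\delta|^{q^m})$. The norm of conjugation by $b\,\sigma(b)\cdots\sigma^{m-1}(b)$ grows at most exponentially in $m$, because $b$ lies in $\cP_\varpi(\bW[1/\varpi])$ up to a central element. Hence
\[
 h=\lim_{m\to\infty}g\,\sigma(g)\cdots\sigma^m(g)\bigl(b\,\sigma(b)\cdots\sigma^m(b)\bigr)^{-1}
\]
exists as a meromorphic function, and $g\,\sigma(h)=hb$. So $\sigma(e^{-1}h)=e^{-1}hb$. Thus $e^{-1}h$ exhibits the bundle $\cE_b$ with Frobenius $b\sigma$ as a modification of the trivial bundle at the legs. This defines $\cG^I\to\mathrm{Mod}$.

\emph{The Satake sheaves.} Near any point, $e^{-1}h$ equals a finite segment of the word
\begin{equation}\label{eq:word}
 \cdots\sigma^{-1}(g_1)\cdots\sigma^{-1}(g_n)\;g_1\cdots g_n\;\sigma(g_1)\cdots\sigma(g_n)\cdots
\end{equation}
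multiplied on both sides by regular elements. The loci where one leg equals a given Frobenius translate of another are closed and locally finite. So, locally on $(\Spd C)^I$, we can order the legs in such a way that any two which meet come in the order of their occurrence in \eqref{eq:word}. The word then lifts our map to the convolution stack for this order.

Two such orders differ only on disjoint legs. So the convolution stacks glue, together with the twisted products of the $\cS_{V_i}$. By (F1), the identifications of the direct image with $\cS_V$ glue as well. Adjunction gives a morphism from the pullback of $\cS_V$ to $\boxtimes\cS_{V_i}$. It depends only on the word \eqref{eq:word}, and not on the position of its origin.

\emph{The local systems.} Let $\cK$ be a commutative multiplicative Weil sheaf on a commutative group. Its Frobenius structure gives a basis $\mathbf e(c)$ of the fiber at $c\,\sigma(c)^{-1}$, which is multiplicative in $c$. On the image of the Lang map, this identifies $\cK$ with the pushout of the Lang torsor by the trace function.

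We have $\lambda(e)-\lambda(e)^q=\lambda(g)$. So the pullback of $\chi_\lambda^{-1}$ is $\cL_\psi(-\lambda(g))$. Consider the open and closed locus where $\bar b$ lies in the image of the Lang map of $A$. There the solutions $e'\in\cJ$ of $b\,\sigma(e')=e'$ form a $J$-torsor, which trivializes $\cE_b$. So the pullback of $\cF$ is the sheaf associated to $\pi|_J$, and $\Xi$ maps it to $\cK_\rho(\bar b)$. On the complement, we use the zero map. By multiplicativity, we get a morphism from the pullback of $\chi_\lambda^{-1}\otimes\cF$ to $\boxtimes\cM$.

\emph{The properties.} Naturality for one leg is clear. For $V=\mathbf1$, the support is the acyclic group in the proof of Lemma \ref{lem:G}. We may evaluate at $(g,b)=(1,1)$ with $e=e'=h=1$, and we get $\Xi$. On the diagonal, the construction factors through the multiplication of $\cG$. This gives the claim 2 by Lemma \ref{lem:kun}. The Galois action changes only the maps to $\Spd C$, and not the elements $g_i$ and $b_i$. This gives the claim 3.

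For the claim 4, consider the rotation
\[
 (g_1,\dots,g_n)\longmapsto(g_2,\dots,g_n,\sigma(g_1)),
\]
and the same for the $b_i$. It does not change the word \eqref{eq:word}. It replaces $(e,e',h)$ by
\[
 (g_1^{-1}e,\ b_1^{-1}e',\ g_1^{-1}hb_1).
\]
So it does not change the two torsors or the modification $e^{-1}he'$. It multiplies $\mathbf e(\bar e')$ by $\mathbf e(\bar b_1)^{-1}$, which is the Frobenius isomorphism between the fibers of $\cK_\rho$ at $\bar b_1$ and $\sigma(\bar b_1)$. The same holds for $\cL_\psi$. Now $(\gamma_i^\dagger)$ applies $\sigma$ to the entries in $I_1$, and reading the result in the order $o'$ is a composite of such rotations. So $(\gamma_i^\dagger)$ carries the construction for $o$ to the construction for $o'$. The claim 4 follows by taking pullbacks.
\end{proof}

\section{Traces}\label{sec:tr}
\begin{prop}\label{prop:frob}
The parameter $\varphi_\pi$ satisfies the condition {\rm(i)} of Proposition \ref{prop:char}.
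\end{prop}
\begin{proof}
We take $(t,u_1)=(\varpi^\flat,1)$. We put $V=\bigotimes_{i=1}^nV_i$, and add one leg carrying $V^\vee$. Let $o$ be the order $(V_1,\dots,V_n,V^\vee)$, and $o'$ the order $(V^\vee,V_1,\dots,V_n)$. Let
\[
 \mathrm{coev}\colon\mathbf1\to V^\vee\otimes V,\qquad\mathrm{ev}\colon V\otimes V^\vee\to\mathbf1
\]
be the duality maps. Let $\alpha\colon\mathbf1\to V\otimes V^\vee$ be $(1\otimes\phi)\circ\mathrm{coev}$ followed by the flip. We put $\gamma=(\gamma_1,\dots,\gamma_n,1)$. We take $v\in\pi^{\chi_\lambda}$ with $\Xi(v)=1$.

By (F3) and Proposition \ref{prop:r}, we have
\[
 \tr\Bigl(\phi\circ\bigotimes\varphi_\pi(\gamma_i)\Bigr)=\Xi(T_{\mathrm{ev}}\,\gamma\,T_\alpha v)=F(\mathrm{ev})\bigl(r_o(\gamma\,T_\alpha v)\bigr)=F(\mathrm{ev})\bigl(\gamma\,r_{o'}(T_\alpha v)\bigr).
\]
In the last expression, the two factors $F(V^\vee)$ and $F(V)$ are exchanged by the flip of vector spaces. By the sign in (F1) and Proposition \ref{prop:r}.2, we have
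\[
 r_{o'}(T_\alpha v)=(-1)^{|V|}\,(1\otimes F(\phi))\,F(\mathrm{coev})(1).
\]
Since $F$ is monoidal, $F(\mathrm{coev})$ and $F(\mathrm{ev})$ are duality maps for $F(V)$. Hence
\begin{equation}\label{eq:tr}
 \tr\Bigl(\phi\circ\bigotimes\varphi_\pi(\gamma_i)\Bigr)=(-1)^{|V|}\tr\Bigl(F(\phi)\circ\bigotimes\gamma_i;\ F(V)\Bigr).
\end{equation}

The functor \eqref{eq:tau} is the twist of $F$ by $\cN$. We write $\gamma_i=\iota_i\gamma_1$ with $\iota_i$ of degree $0$. Each $\iota_i$ preserves the grading of $F(V_i)$ by $\pi_0(A)$. So the operator $F(\phi)\circ\bigotimes\iota_i$ preserves the grading of $F(V)$, and the twist tensors it with the identity of each line $\cN_a$. The element $\gamma_1$ permutes the graded pieces. Only the fixed pieces contribute to the trace, and on each of them $\cN$ gives the factor $(-1)^{|V|}$. So the right hand side of \eqref{eq:tr} is $\tr(\phi\circ\bigotimes\tau_{\lambda,\rho}(\gamma_i))$.
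\end{proof}

\begin{prop}\label{prop:depth}
The parameter $\varphi_\pi$ satisfies the condition {\rm(ii)} of Proposition \ref{prop:char}.
\end{prop}
\begin{proof}
Let $\gamma\in W_K^1$. We show that some pair $(t,u_1)$ is fixed by $\gamma$. This is clear in characteristic $p$. Assume that $K$ has characteristic $0$. The closed subgroup generated by $\gamma$ is procyclic, so it contains no ramification subgroup. Hence its fixed field is deeply ramified \cite[Theorem 2.13]{CG}, and the completion $E$ of this field is perfectoid. The kernel of $W_{\cO_K}(\cO_{E^\flat})\to\cO_E$ is generated by an element $[\xi_0]+\varpi\xi_1$, where $\xi_1$ is a unit. Dividing by $\xi_1$, we get a generator $\varpi-[t]u_1$ with $u_1\equiv1\bmod\varpi$. We lift $u_1$ by its Teichm\"uller expansion.

For this pair, $\gamma$ acts trivially on $F(V)$ by Lemma \ref{lem:ram}. We use two legs carrying $V$ and $V^\vee$, and take $\alpha$ and $v$ as above with $\phi=1$. By Proposition \ref{prop:r}.3, we have $r_o((\gamma,1)T_\alpha v)=r_o(T_\alpha v)$. We apply $F(\mathrm{ev})$ and use (F3). This gives $\tr(\varphi_\pi(\gamma);V)=\dim V$.
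\end{proof}

Theorem \ref{thm:main} follows from Propositions \ref{prop:char}, \ref{prop:frob} and \ref{prop:depth}.

\section{Examples}\label{sec:ex}
\subsection{General linear groups}
Let $\bH=\mathit{GL}_n$ and $N=n$. Let $\omega\in\mu_n$ act by conjugation by $\mathrm{diag}(\omega^{n-1},\dots,\omega,1)$. Then $G=\mathit{GL}_n$ and $d=1$. The space $\fh_1$ consists of the cyclic matrices $M$ with entries $x_1,\dots,x_n$. A functional $\lambda(M)=\sum\lambda_ix_i$ is stable if and only if all $\lambda_i$ are non-zero. The corresponding representations are the simple supercuspidal representations.

Let $V$ be the standard representation. The support of $\cS_V$ in $\Gamma_t$ is
\[
 \{1-\zeta M\mid x_1\cdots x_n=t^{-1}\}.
\]
So $\Kl_V$ is the fiber at $\lambda_1\cdots\lambda_n/t$ of the classical Kloosterman sheaf of rank $n$, twisted to weight zero. The critical points are given by $\lambda_1x_1=\dots=\lambda_nx_n$, and $a(y)=-\zeta M$. Their number is the prime-to-$p$ part of $n$.

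The group $\pi_0(A)$ is infinite cyclic. So $B=1$, and the rectifier is the unramified character with value $(-1)^{n-1}$. For $p\mid n$, Theorem \ref{thm:main} shows that \eqref{eq:tau} is isomorphic to the representation constructed in \cite{IT}. The same formula covers the division algebras, where the Frobenius permutes the $x_i$ cyclically.

\subsection{A non-commutative rectifier}
Let $p\neq2$ and $n\geq2$. Let $\bH=\mathit{SO}_{2n+1}$ and $N=2$. Let $\mu_2$ act by an involution which inverts a maximal torus $T$. Let $\lambda\in(\Lie T)^*$ be regular. Over $\bar k$, the points of $\Gr^\lambda$ are
\[
 y_\mu=\mu\Bigl(\frac{1-\zeta}{1+\zeta}\Bigr)\qquad(\mu\in X_*(T)=\mathbb Ze_1\oplus\dots\oplus\mathbb Ze_n),
\]
and $a(y_\mu)=\mu(-1)$.

Let $V$ be the standard representation of $\hG=\mathit{Sp}_{2n}$. The support of $\cS_V$ is a quadric of dimension $2n-1$. The critical scheme of $f$ on it is the scheme of isotropic eigenlines of $\lambda$, which is reduced. So $y_{e_1}$ is a non-degenerate critical point, and $\Kl_{V,y_{e_1}}$ is a line. An element $a\in T[2]$ acts on this line by its determinant on the tangent space. This is the $(2n-1)$-st power of the first coordinate of $a$. Hence $a(y_{e_2})$ acts trivially. Both $y_{e_1}$ and $y_{e_2}$ are odd, so
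\[
 B(y_{e_2},y_{e_1})=-1 .
\]
Thus $V\mapsto\Kl_V$ is not symmetric for the monoidal structure \eqref{eq:conv}, and the extension $\cN$ is not commutative.

\end{document}
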